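# σ-fragmentable and descriptive Banach spaces without Kadec norms

Claude

*Autonomous unpublished manuscript*

**Abstract.** We disprove, in ZFC, the conjecture that every σ-fragmentable Banach space has an equivalent Kadec norm. It fails at two separate points: there is a σ-fragmentable space that is not weakly Čech-analytic, and there is a descriptive space with no equivalent Kadec–Klee norm. Both are spaces C(K) with K scattered, built from almost disjoint families of brooms in the spirit of Talagrand and Kovařík. For such C(K) we also prove that weak Čech-analyticity is equivalent to descriptiveness. Finally, we show that every Banach space with a Fréchet smooth norm has an equivalent locally uniformly rotund norm, so no counterexample can be Fréchet smooth.

## 1. Introduction

Let X be a real Banach space. A norm on X is *Kadec* if the weak and norm topologies agree on its unit sphere. A Kadec norm is *Kadec–Klee*: if $x_n\to x$ weakly and $\|x_n\|\to\|x\|$, then $\|x_n-x\|\to0$. Locally uniformly rotund (LUR) norms are Kadec.

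Consider covers $X=\bigcup_{n<\omega}X_n$.

- X has property *SLD* (also called *descriptive*, or *JNR*) if for every ε>0 there is a cover such that each point of each $X_n$ has a relative weak neighbourhood in $X_n$ of diameter less than ε.
- X is *σ-fragmentable* if for every ε>0 there is a cover such that each nonempty subset of each $X_n$ has a nonempty relatively weakly open subset of diameter less than ε.

For $C_p(K)$ we use the same terms with the pointwise topology in place of the weak one. These versions imply the weak ones.

A Tychonoff space H is *Čech-analytic* if it is the projection of a Čech-complete subspace of $H\times\omega^\omega$. This property passes to closed subspaces.

The work of Edgar and Schachermayer [E], Jayne, Namioka and Rogers [JNR1, JNR2], Hansell [Han], Oncina [O] and Raja [R] gives

$$
\text{Kadec renormable}\Rightarrow\text{SLD}\Rightarrow\text{Borel in }(X^{**},w^*)\Rightarrow\text{weakly Čech-analytic}\Rightarrow\sigma\text{-fragmentable}.\tag{1}
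$$

SLD also implies that the weak and norm Borel sets coincide.

### Previous results

It has been conjectured since the early 1990s that every σ-fragmentable Banach space has an equivalent Kadec norm; see [H1, §1]. To my knowledge, no implication in (1) was known to be strict. The main results towards converses were these.

- Haydon [H1] proved the conjecture for $C_0(T)$, where T is a tree.
- Namioka and Pol [NP] characterized σ-fragmentability by a weakened form of Čech-analyticity.
- Raja [R] showed that SLD yields a positively homogeneous, possibly nonconvex, function with the Kadec property. Ferrari, Oncina, Orihuela and Raja [FOOR] obtained a Kadec F-norm.
- Avilés and Guerrero Sánchez [AG, Problems 1.1 and 1.2] ask whether scattered subspaces of $C_p(K)$, K compact, are σ-discrete, and whether σ-fragmentability implies SLD. They prove special cases of the first statement.

### New results

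All results are in ZFC.

**Theorem A.** There is a scattered compact space K such that:

1. $C_p(K)$, and hence C(K), is σ-fragmentable.
2. C(K) has no equivalent Kadec–Klee norm, and $C_p(K)$ has a scattered subspace that is not σ-discrete.
3. C(K) is not Čech-analytic in the weak or the pointwise topology. In particular, it fails SLD and is not Borel in its bidual.
4. The weak and norm Borel sets of C(K) differ.

**Theorem B.** There is a scattered compact space $\widetilde K$ such that $C_p(\widetilde K)$, and hence $C(\widetilde K)$, has SLD, but $C(\widetilde K)$ has no equivalent Kadec–Klee norm.

Thus the first and last implications in (1) are strict, even for Asplund spaces, and both problems from [AG] have negative answers. The next theorem decides the other two implications for the class containing our examples. I do not decide those two for general Banach spaces.

**Theorem C.** If K is a scattered compact space and C(K) is weakly Čech-analytic, then $C_p(K)$ has SLD.

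Haydon [H2] proved that X is LUR renormable when its dual norm is LUR. That hypothesis implies Fréchet smoothness, and we show that Fréchet smoothness suffices.

**Theorem D.** Every Banach space with a Fréchet differentiable norm has an equivalent LUR norm.

### Method

Theorems A and B use the central idea of Kovařík's study [K, §7] of Talagrand's space [T]. A *broom* is built recursively by joining countably many simpler brooms. One takes an almost disjoint family of brooms so rich that every proposed descriptive representation has a broom as a *witness*. If each broom is compactified by one point, the witness forces a forbidden point into the represented set.

We compactify at every stage of the recursion, and obtain witnesses by club guessing instead of Baire category. We also add a second ordinal rank running opposite to the recursion, which yields σ-fragmentability. The proofs of Theorems C and D do not use brooms.

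We use two standard facts about a scattered compact space K. Every $f\in C(K)$ has countable range. Every Radon measure on K is atomic, so the weak and pointwise topologies agree on bounded subsets of C(K).

## 2. Broom systems

A *broom system* is a set L with an ordinal-valued *level* function ℓ and, for each $y\in L$, a countable set ch(y) of *children* of smaller level. Define the *broom* of y recursively by

$$A_y=\{y\}\cup\bigcup_{p\in \operatorname{ch}(y)}A_p .$$

We require:

- **(B1)** The sets $A_p$, $p\in\operatorname{ch}(y)$, are pairwise disjoint.
- **(B2)** If $z\ne y$ and $\ell(z)\le\ell(y)$, then $A_z$ meets $A_p$ for only finitely many $p\in\operatorname{ch}(y)$.

Each $A_y$ is countable, and $q\in A_y$ implies $A_q\subset A_y$. Each $q\in A_y$ is reached by a unique chain of successive children $y=q_0,q_1,\dots,q_d=q$. Write $d_y(q)=d$.

Declare $U\subset L$ open if, for every $y\in U$, it contains $A_p$ for all but finitely many children p of y. The sets

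$$V(y,F)=A_y\setminus\bigcup_{p\in F}A_p\qquad(F\subset\operatorname{ch}(y)\text{ finite})$$

are open and form a neighbourhood base at y. Put $h_y=\mathbf 1_{A_y}$.

**Lemma 1.** L is Hausdorff and scattered, and each $A_y$ is compact and open. Every locally constant real function with compact support is a finite linear combination of the functions $h_y$.

*Proof.* If $z\neq y$ and $\ell(z)\le\ell(y)$, then (B2) gives some $V(y,F)$ disjoint from $A_z$. A point of least level in a set is isolated in that set. Compactness of $A_y$ follows by induction, because every neighbourhood of y contains all but finitely many of its children's brooms.

Let $f\ne0$ be locally constant with compact support S. Finitely many brooms $A_y$ with $y\in S$ cover S. So the level function attains a maximum on S, at finitely many points. Subtracting $f(y)h_y$ for these points gives zero or lowers that maximum. Induction finishes the proof. ∎

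### The construction

Let $\kappa=\mathfrak c^+$. We use Shelah's club guessing theorem [S, Ch. III], valid for every regular $\kappa\ge\omega_2$:

> One can assign to each δ<κ of cofinality ω a strictly increasing sequence $(\delta_k)_{k<\omega}$ cofinal in δ, so that every closed unbounded (club) subset of κ contains all terms of one of these sequences.

Fix such sequences. Also fix an almost disjoint family of $\mathfrak c$ infinite subsets of ω.

We construct L by recursion on the level δ<κ, with at most $\mathfrak c$ points on each level. Each point y receives a second rank $\rho(y)\le\ell(y)$. Each child p of y receives a sign $s(y,p)=\pm1$.

On every level δ, put one childless point with $\rho=\delta$. If δ has cofinality ω, a *template at δ* is a pair $t=(\beta,(p_{k,i})_{k,i<\omega})$ with

$$\beta<\delta_0,\qquad \delta_k\le\rho(p_{k,i})\le\ell(p_{k,i})<\delta_{k+1}.$$

There are at most $\mathfrak c$ points below level δ, hence at most $\mathfrak c$ templates at δ. Assign to them distinct members $a_t$ of the almost disjoint family.

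For each template t, write $a_t=\{k_0<k_1<\cdots\}$. Add a new point $y_t$ of level δ with $\rho(y_t)=\beta$. Its children are the points $p_{k_i,i}$ for $i<\omega$, with signs $(-1)^i$.

By induction,

$$q\in A_y\setminus\{y\}\quad\Longrightarrow\quad \rho(y)<\rho(q)\le\ell(q)<\ell(y).\tag{2}$$

So the broom of the child $p_{k_i,i}$ has all its levels in $[\delta_{k_i},\delta_{k_i+1})$. This gives (B1), and gives (B2) when $\ell(z)<\ell(y)$. For equal levels, (B2) follows from almost disjointness of the sets $a_t$.

From now on L denotes this system. Call $Z\subset L$ *large* if $\rho[Z]$ is unbounded in κ. The set L itself is large.

**Lemma 2 (witnesses).** Let $\mathcal Z$ be a countable family of subsets of L, and let $C\subset\kappa$ be a club. For each $p\in L$, let $G_p\subset L\setminus A_p$ be countable. For every sufficiently large β<κ there is a non-isolated point y with $\rho(y)=\beta$ and $\ell(y)\in C$ such that:

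- **(i)** every $Z\in\mathcal Z$ containing y is large;
- **(ii)** for every large $Z\in\mathcal Z$ and every sign s, there is $p\in\operatorname{ch}(y)\cap Z$ with $s(y,p)=s$ and $A_y\cap G_p=\emptyset$.

*Proof.* We may assume $L\in\mathcal Z$. For large Z, we claim there is $\beta_Z<\kappa$ such that for every α<κ some $p=p(Z,\alpha)\in Z$ satisfies

$$\rho(p)\ge\alpha,\qquad \ell[G_p]\cap[\beta_Z,\alpha)=\emptyset .$$

Otherwise, for every β there is α>β such that $\ell[G_p]$ meets $[\beta,\alpha)$ whenever $p\in Z$ and $\rho(p)\ge\alpha$. Choose $\omega_1$ disjoint intervals of this kind, and then $p\in Z$ with ρ(p) above all of them. This contradicts the countability of $G_p$.

Let β exceed $\beta_Z$ for every large $Z\in\mathcal Z$, and exceed $\sup\rho[Z]$ for every other $Z\in\mathcal Z$. Then (i) holds for any y with $\rho(y)=\beta$.

Choose a club $C'\subset C\cap(\beta,\kappa)$ with the following property. Whenever $\alpha<\gamma\in C'$ and $Z\in\mathcal Z$ is large, the point $p=p(Z,\alpha)$ and all points of $G_p$ have level below γ. Choose δ with every $\delta_k\in C'$. Then $\delta\in C$.

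List the large members of $\mathcal Z$ as $(Z_i)_{i<\omega}$, each occurring at both an even and an odd index. Then $t=(\beta,(p(Z_i,\delta_k))_{k,i})$ is a template at δ. Put $y=y_t$.

For a child $p=p(Z_i,\delta_k)$ of y, the levels of $G_p$ lie in $[0,\beta)\cup[\delta_k,\delta_{k+1})$. The only points of $A_y$ on these levels belong to $A_p$. Hence $A_y\cap G_p=\emptyset$, which proves (ii). ∎

**Lemma 3.** For every function $c:L\to\mathbb R$ there are $p\in L$ and sequences $(y_n^+)$, $(y_n^-)$ such that, for each sign s:

- p is a child of every $y_n^s$, with sign s;
- $c(y_n^s)\to c(p)$;
- the sets $A_{y_n^s}\setminus A_p$, $n<\omega$, are pairwise disjoint.

*Proof.* The sequences can be chosen recursively once we find p with the following property. For every sign s, rational open interval $I\ni c(p)$ and countable $G\subset L\setminus A_p$, there is y with

$$p\in\operatorname{ch}(y),\quad s(y,p)=s,\quad c(y)\in I,\quad A_y\cap G=\emptyset.$$

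Suppose that every p fails this for some triple $(s_p,I_p,G_p)$. Apply Lemma 2 to these $G_p$ and the countable partition of L according to $(s_p,I_p)$. The witness y has a child p with $(s_p,I_p)=(s_y,I_y)$, with $s(y,p)=s_p$, and with $A_y\cap G_p=\emptyset$. Since $c(y)\in I_y=I_p$, this is a contradiction. ∎

## 3. Proof of Theorem A

Let $K=L\cup\{\infty\}$ be the one-point compactification of L. It is scattered.

### Part 1: σ-fragmentability

Well-order L by ≺ so that $\rho(y)<\rho(z)$ implies $y\prec z$. By (2), y is the ≺-least point of $A_y$. Let $E_n$ consist of the functions

$$\sum_{i=1}^n a_ih_{y_i},\qquad y_1\prec\dots\prec y_n,\quad a_i\ne0 .$$

We claim that $E_n$ is scattered in the pointwise topology. Given a nonempty $Y\subset E_n$, choose $f=\sum a_ih_{y_i}\in Y$ with $(y_1,\dots,y_n)$ lexicographically least. Suppose that $g=\sum b_ih_{z_i}\in Y$ agrees with f at $y_1,\dots,y_n$.

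Assume inductively that $z_j=y_j$ and $b_j=a_j$ for $j<i$. Minimality gives $y_i\preceq z_i$. Evaluating at $y_i$ and cancelling the common terms gives $a_i=b_ih_{z_i}(y_i)$. Thus $y_i\in A_{z_i}$, which forces $z_i=y_i$ and $b_i=a_i$. Hence $g=f$, so f is isolated in Y.

We pass to arbitrary functions by a standard reduction (see [AG, §1] for its history). Fix ε>0. Every $f\in C(K)$ has countable compact range. This range is covered by a finite family $\mathcal I$ of disjoint closed rational intervals of length less than ε. Let $\theta_{\mathcal I}$ map each of these intervals to its left endpoint. By Lemma 1, f belongs to one of the countably many sets

$$X_{\mathcal I,a,n}=\Big\{f: f[K]\subset\bigcup\mathcal I,\ \ \theta_{\mathcal I}\circ f-a\in E_n\Big\},\qquad a\in\mathbb Q.$$

On this set, $f\mapsto\theta_{\mathcal I}\circ f-a$ is a pointwise continuous map into a scattered space, and its fibres have diameter less than ε. Given a nonempty subset, the fibre over an isolated point of its image is relatively open. This proves Part 1.

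### Part 2: norms and scattered subspaces

For any c, the points from Lemma 3 satisfy $h_{y_n^+}\to h_p$ pointwise, hence weakly, while $\|h_{y_n^+}-h_p\|_\infty=1$.

Given an equivalent norm $|||\cdot|||$, take $c(y)=|||h_y|||$. This shows that the norm is not Kadec–Klee.

The set $\{h_y:y\in L\}\subset E_1$ is scattered. Given a countable partition of it, let $c(y)\in\mathbb N$ be the index of the piece containing $h_y$. Then $h_p$ is not isolated in its piece. So the set is not σ-discrete.

### Part 3: failure of Čech-analyticity

Let H be the set of indicators of compact open subsets of L. It is closed in $C_p(K)$. Both its weak and its pointwise topology are the one induced from $2^L$. It therefore suffices to show that H is not Čech-analytic.

Suppose it is. A Čech-complete subspace is $G_\delta$ in its closure. So there are $P\subset H\times\omega^\omega$ projecting onto H and open sets $W_n\subset2^L\times\omega^\omega$ with

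$$P=\overline P\cap\bigcap_nW_n.\tag{3}$$

For a finite partial function e, write [e] for the basic open set of its extensions. For each $p\in L$ choose $\sigma_p$ with $(h_p,\sigma_p)\in P$. Choose finite sets $F_{p,n}\subset L$ and finite initial segments $\nu_{p,n}$ of $\sigma_p$ with

$$[h_p|F_{p,n}]\times[\nu_{p,n}]\subset W_n .$$

Put $G_p=\bigcup_nF_{p,n}\setminus A_p$ and $Z_{n,\nu}=\{p:\nu_{p,n}=\nu\}$.

For every basic set $[e]\times[\nu]$ containing some $(h_z,\sigma_z)$ with $z\in L$, choose such a point $z(e,\nu)$. There are at most $\mathfrak c$ points below each level. Hence there is a club C such that, for $\delta\in C$, the point $z(e,\nu)$ lies below level δ whenever the domain of e does.

Let y be a witness from Lemma 2 for these data, and put $\delta=\ell(y)$. Set

$$g=\mathbf 1_{A_y\setminus\{y\}}.$$

Since y is not isolated, $g\notin H$. We obtain a contradiction by showing that $(g,\sigma_y)\in P$.

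*First, $(g,\sigma_y)\in\overline P$.* Let $F\subset L$ be finite and let ν be an initial segment of $\sigma_y$. Let e be the restriction of $h_y$ to the part of F below level δ. Then $z=z(e,\nu)$ is defined and has level below δ. Both $h_z$ and g vanish on all levels $\ge\delta$, so $(h_z,\sigma_z)\in[g|F]\times[\nu]$.

*Second, $(g,\sigma_y)\in W_n$ for every n.* By Lemma 2, y has a child p with $\nu_{p,n}=\nu_{y,n}$ and $A_y\cap G_p=\emptyset$. The function g equals 1 on $A_p$ and 0 on $G_p$. So it agrees with $h_p$ on $F_{p,n}$, and $(g,\sigma_y)\in W_n$.

By (3), $(g,\sigma_y)\in P$, a contradiction.

### Part 4: Borel sets

The set $Q=\{h_y:\rho(y)\text{ is even}\}$ is norm closed. Suppose it is weakly Borel. Then it belongs to the σ-algebra on H generated by countably many relatively open sets $O_n$.

Put $Z_n=\{p:h_p\in O_n\}$. For $p\in Z_n$ choose a finite $F_{p,n}$ with $H\cap[h_p|F_{p,n}]\subset O_n$. Let $G_p$ be the union of the sets $F_{p,n}\setminus A_p$.

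Every witness y from Lemma 2 satisfies

$$h_y\in O_n\iff Z_n\text{ is large}.$$

The forward implication is (i). For the converse, (ii) gives $p\in Z_n$ with $h_y|F_{p,n}=h_p|F_{p,n}$.

Thus no $O_n$ separates the functions $h_y$ of two witnesses. But there are witnesses with ρ(y) of either parity, and Q separates their functions. This contradiction completes the proof. ∎

## 4. Proof of Theorem B

We replace each point of L by a countable fibre. A shift in the fibres will produce SLD, while an averaging identity will obstruct Kadec–Klee norms.

Let $J_n=\{n\}\times\{\pm1\}$ and $J=\bigcup_{n<\omega}J_n$. For a sign s, define $T_s:J\to J$ by

$$T_s(0,e)=(0,e),\qquad T_s(1,e)=(0,se),\qquad T_s(j,e)=(j-1,e)\quad(j\ge2).$$

Put $\widetilde L=L\times J$. Give $(y,\tau)$ level ℓ(y). Its children are the pairs $(p,\tau')$ with $p\in\operatorname{ch}(y)$ and $T_{s(y,p)}\tau'=\tau$.

For $q\in A_y$ with chain $y=q_0,\dots,q_d=q$, put

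$$T_{y,q}=T_{s(q_0,q_1)}\circ\dots\circ T_{s(q_{d-1},q_d)},$$

with $T_{y,y}$ the identity. This map is finite-to-one, and

$$T_{y,q}[J_n]=J_{\max(n-d_y(q),0)}.\tag{4}$$

The broom of $(y,\tau)$ is

$$\widetilde A_{y,\tau}=\{(q,\tau'):q\in A_y,\ T_{y,q}\tau'=\tau\}.$$

For fixed y, these brooms partition $A_y\times J$. This fact, conditions (B1) and (B2) for L, and the finite fibres of $T_s$ give (B1) and (B2) for $\widetilde L$. So Lemma 1 applies to $\widetilde L$. The projection $\widetilde L\to L$ is continuous, again because $T_s$ is finite-to-one.

Let $\widetilde K$ be the one-point compactification of $\widetilde L$.

### There is no equivalent Kadec–Klee norm

Define $u:J\to\mathbb R$ by $u(0,e)=e$ and $u(j,e)=0$ for $j\ge1$. Then

$$\tfrac12(u\circ T_++u\circ T_-)=u.\tag{5}$$

Put

$$x_y=\mathbf 1_{\widetilde A_{y,(0,1)}}-\mathbf 1_{\widetilde A_{y,(0,-1)}}\in C(\widetilde K).$$

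Thus $x_y(q,\tau)=u(T_{y,q}\tau)$ for $q\in A_y$, and $x_y$ vanishes elsewhere.

Let $|||\cdot|||$ be an equivalent norm. Apply Lemma 3 to $c(y)=|||x_y|||$, and set

$$z_n=\tfrac12(x_{y_n^+}+x_{y_n^-}).$$

By (5), $z_n=x_p$ on $A_p\times J$. At any other point, $x_p$ vanishes and at most two of the $z_n$ are nonzero. Hence $z_n\to x_p$ pointwise, and therefore weakly.

Convexity gives $\limsup|||z_n|||\le|||x_p|||$. Weak lower semicontinuity then gives $|||z_n|||\to|||x_p|||$.

However, $x_y(q,(0,1))=h_y(q)$ for all y and q. So $z_n-x_p\ge\frac12$ at the point $(y_n^+,(0,1))$. The norm is therefore not Kadec–Klee.

### Property SLD

For $f\in C_0(\widetilde L)$, put

$$m_n(q)=\max_{\tau\in J_n}|f(q,\tau)|,\qquad S_f(n,r)=\{q\in L:|m_n(q)-m_0(q)|>r\},$$

where r>0 is rational. For fixed q, n and r, the condition $q\in S_f(n,r)$ is pointwise open in f. We need two facts.

**(a)** *Each $S_f(n,r)$ is relatively compact in L, and $\lim_n m_n(q)=0$ for each q.*

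Indeed, $\{|f|\ge r\}$ is covered by finitely many brooms $\widetilde A_{y,\tau}$. Each projects into the compact set $A_y$ and meets each fibre $\{q\}\times J$ in a finite set.

**(b)** *Given y, n and η>0, there is a finite $F\subset\operatorname{ch}(y)$ such that*

$$|m_n(q)-m_{\max(n-d_y(q),0)}(y)|<\eta\qquad\text{for all }q\in V(y,F).$$

To see this, use continuity of f at the finitely many points $(y,\tau)$ with $\tau\in J_0\cup\dots\cup J_n$. It gives F such that $|f(q,\tau')-f(y,T_{y,q}\tau')|<\eta$ for $q\in V(y,F)$ and $\tau'\in J_n$. Now apply (4).

For a finite sequence $w=((n_i,r_i))_{i=1}^k$, define

$$U_0=\emptyset,\qquad F_i=S_f(n_i,r_i)\setminus U_{i-1},\qquad U_i=U_{i-1}\cup\bigcup_{q\in F_i}A_q.$$

Call w *admissible for f* if every $F_i$ is finite. In that case $U_f(w)=U_k$ is compact and open.

Since $q\in A_y$ implies $A_q\subset A_y$, the set $U_i$ is the union of all $A_q$ with $q\in\bigcup_{j\le i}S_f(n_j,r_j)$. Consequently, the concatenation of two admissible sequences is admissible, and the sets $U_f(w)$ form an upward directed family. Let Ω be their union and put $R=L\setminus\Omega$.

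**Claim.** *f vanishes on $R\times J$.*

Suppose not. By (a), there is a least $n\ge1$ such that $m_n(q_0)\ne m_0(q_0)$ for some $q_0\in R$. Choose r with $q_0\in S:=S_f(n,r)$.

Let $y\in R$. By minimality, $m_j(y)=m_0(y)$ for all $j<n$. If $q\ne y$ is close enough to y, then $d_y(q)\ge1$, and (b) puts both $m_n(q)$ and $m_0(q)$ within r/2 of $m_0(y)$. Thus $q\notin S$.

So all accumulation points of S lie in Ω. By (a) they form a compact set, which lies in some $U_f(w)$. The relatively compact set $S\setminus U_f(w)$ has no accumulation point, and is therefore finite. Hence w followed by $(n,r)$ is admissible. This gives $q_0\in\Omega$, a contradiction, and the claim follows.

Now fix ε>0. For each compact open $U\subset L$, the set $U\times J$ is countable and clopen in $\widetilde L$. Fix a dense sequence $(g_{U,j})_j$ in the separable subspace $C_0(U\times J)$ of $C_0(\widetilde L)$.

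By the claim and compactness, each f has an admissible w with $\{|f|\ge\varepsilon\}\subset U_f(w)\times J$. Choose such a w, and then j with

$$\|f-g_{U_f(w),j}\|_\infty<\varepsilon .$$

Assign to f the *type* $(w,|F_1|,\dots,|F_k|,j)$. There are only countably many types.

The conditions $F_i\subset S_{f'}(n_i,r_i)$, $i\le k$, define a pointwise neighbourhood of f. Suppose $f'$ lies in this neighbourhood and has the same type as f. Denote its sets by $F_i'$ and $U_i'$.

If $U'_{i-1}=U_{i-1}$, then $F_i\subset F_i'$. The cardinalities agree, so $F_i'=F_i$ and $U_i'=U_i$. By induction $U_{f'}(w)=U_f(w)$. Hence $f'$ is within ε of the same function $g_{U_f(w),j}$.

Each type class therefore has local diameter at most 2ε. Finally, classify $f\in C(\widetilde K)$ by the type of $f-f(\infty)$ and the integer part of $f(\infty)/\varepsilon$. These classes have local diameter at most 3ε. ∎

**Remark.** L and $\widetilde L$ are locally countable, so the $\omega_1$-th Cantor–Bendixson derivatives of K and $\widetilde K$ are contained in $\{\infty\}$. This is optimal: Haydon and Rogers [HR] proved that C(K) is LUR renormable whenever $K^{(\omega_1)}=\emptyset$.

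## 5. Proof of Theorem C

In this section K is any scattered compact space with C(K) weakly Čech-analytic. Then $C_p(K,\{0,1\})$ is Čech-analytic.

It suffices to prove that this space is σ-discrete. Its finite powers are then σ-discrete too. With $\mathcal I$ as in Section 3, the map $f\mapsto(\mathbf 1_{f^{-1}[I]})_{I\in\mathcal I}$ is pointwise continuous on $\{f:f[K]\subset\bigcup\mathcal I\}$ and has fibres of diameter less than ε. This gives SLD.

We use a standard consequence of compactness:

> (∗) A function $x\in C(K,\{0,1\})$ lies outside a Boolean subalgebra B′ if and only if x separates two points that B′ does not separate.

In particular, subalgebras are closed in $C_p(K,\{0,1\})$, hence Čech-analytic. We prove by induction on $\lambda=|B|$ that every subalgebra B is σ-discrete. The countable case is trivial, so let λ be uncountable.

Represent $B\subset2^K$ by P and $(W_n)$ as in (3). For $x\in B$ choose $\sigma_x$ with $(x,\sigma_x)\in P$. Choose initial segments $\nu_n(x)$ of $\sigma_x$ such that, for some finite $F\subset K$,

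$$[x|F]\times[\nu_n(x)]\subset W_n.\tag{6}$$

Take a continuous increasing chain $(M_\alpha)_{\alpha<\lambda}$ of elementary submodels of a sufficiently large $H(\chi)$ with

$$K,B,P,(W_n)\in M_0,\qquad |M_\alpha|<\lambda,\qquad M_\alpha\in M_{\alpha+1},\qquad B\subset\bigcup_\alpha M_\alpha.$$

Each subalgebra $B_\alpha=B\cap M_\alpha$ is σ-discrete by induction. For $x\in B\setminus B_0$, define α(x) by $x\in B_{\alpha(x)+1}\setminus B_{\alpha(x)}$. It is enough to cover $B\setminus B_0$ by countably many sets on which α is locally constant.

Let Γ(x) be the set of γ such that x separates two points of $K\cap M_{\gamma+1}$ not separated by $B_\gamma$. The condition $\gamma\in\Gamma(x)$ is open in x. By (∗) and elementarity, $\max\Gamma(x)=\alpha(x)$.

Let $\beta_n(x)$ be the least β for which (6) holds with some finite $F\subset K\cap M_{\beta+1}$. Elementarity gives $\beta_n(x)\le\alpha(x)$. Put

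$$\Gamma_n(x)=\{\gamma\in\Gamma(x):\gamma\ge\beta_n(x)\}.$$

**Claim.** *$\Gamma_n(x)$ is finite for some n.*

Suppose not. Let μ be the largest limit ordinal in which $\Gamma(x)\cap\mu$ is cofinal. Only finitely many elements of Γ(x) are $\ge\mu$, so $\beta_n(x)<\mu$ for all n.

For every finite $F\subset K\cap M_\mu$ and every m, elementarity gives a point of $P\cap M_\mu$ in $[x|F]\times[\sigma_x|m]$. By compactness of $2^K$, this net has a cluster point $(g,\sigma_x)\in\overline P$. Here g lies in the closure of $B_\mu$ and agrees with x on $K\cap M_\mu$.

Since $\beta_n(x)<\mu$, we have $(g,\sigma_x)\in W_n$ for all n. Hence $g\in B$. As $B_\mu$ is closed in B, it follows that $g\in B_\mu$.

Thus $g\in B_\gamma$ for all sufficiently large γ<μ. Since $x=g$ on $K\cap M_{\gamma+1}$, no such γ belongs to Γ(x). This contradicts the choice of μ and proves the claim.

Classify x by such an n, by $\nu_n(x)$, and by $|\Gamma_n(x)|$. If $x'$ is in the same class and close enough to x, then $\beta_n(x')\le\beta_n(x)$ and $\Gamma_n(x)\subset\Gamma(x')$. Thus $\Gamma_n(x)\subset\Gamma_n(x')$. These finite sets have equal size, so they are equal. Taking maxima gives $\alpha(x')=\alpha(x)$. ∎

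## 6. Proof of Theorem D

We use the theorem of Moltó, Orihuela and Troyanski [MOT, MOTV]:

> X has an equivalent LUR norm if, for every ε>0, it is a countable union of sets $X_n$ such that each point of $X_n$ lies in an open half-space H with $\operatorname{diam}(H\cap X_n)<\varepsilon$.

Call a map φ from X to a set *slicely constant on Y* if

$$x\notin\overline{\operatorname{conv}}\{x'\in Y:\varphi(x')\ne\varphi(x)\}\qquad\text{for every }x\in Y.$$

Call φ *σ-slicely constant* if countably many such sets Y cover X. This property is preserved by translating the argument and by applying any function to the values.

The next lemma, and the use of Šmulian's criterion after it, adapt techniques from [MOTV]. The final closing-off step is in the spirit of Tacon [Ta].

**Lemma 4.** Suppose φ is σ-slicely constant, and $\psi_t$ is σ-slicely constant for each value t of φ. Then $\Theta(x)=(\varphi(x),\psi_{\varphi(x)}(x))$ is σ-slicely constant.

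*Proof.* Let $(X_i)_i$ and $(X_{t,j})_j$ be the covers for φ and $\psi_t$. It suffices to treat each set

$$Y=\{x\in X_i:x\in X_{\varphi(x),j},\ \|x\|\le R\},\qquad R=1,2,\dots$$

We may assume φ is not constant on Y. Put $Y_t=Y\cap\varphi^{-1}(t)$, and let $d_t$ be the distance function to $\operatorname{conv}(Y\setminus Y_t)$. It is continuous and convex.

For $x\in Y_t$, put $d(x)=d_t(x)>0$ and let $f_x$ be a subgradient of $d_t$ at x. Choose $g_x\in B_{X^*}$ and an integer $k\ge1$ such that $d(x)\ge1/k$ and

$$g_x(x'-x)\le-1/k\quad\text{whenever }x'\in Y_t,\ \psi_t(x')\ne\psi_t(x).$$

Put $\eta=1/(4kR)$. Partition Y according to k and the integer part of $2k\,d(x)/\eta$.

Let $x'$ lie in the same piece as x, with $\Theta(x')\ne\Theta(x)$. We have $f_x(x'-x)\le d_t(x')-d(x)$, so

$$
(f_x+\eta g_x)(x'-x)\le
\begin{cases}
-1/k+2R\eta=-1/(2k),&x'\notin Y_t,\\
\eta/(2k)-\eta/k=-\eta/(2k),&x'\in Y_t.
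\end{cases}
$$

Hence Θ is slicely constant on each piece. ∎

Now let the norm of X be Fréchet differentiable, with derivative $N(x)\in S_{X^*}$ at $x\ne0$. By Šmulian's criterion [DGZ, I.1.4], the sets $\{f\in S_{X^*}:f(x)>q\}$ shrink in norm to N(x) as $q\uparrow\|x\|$. In particular, N is norm continuous.

**Step 1.** *There is a σ-slicely constant map $v:X\to B_X$ with $N(x)(v(x))>\frac12$ for all $x\ne0$.*

The norm-open sets $\{f:f(z)>\frac12\}$, $z\in S_X$, cover the metric space $S_{X^*}$. By Stone's theorem this cover has an open refinement $\bigcup_n\mathcal U_n$ in which each $\mathcal U_n$ is a disjoint family. For each member U, choose $z_U\in S_X$ with $f(z_U)>\frac12$ for all $f\in U$.

For $x\ne0$, choose n, a set $U_x\in\mathcal U_n$ and a rational $q<\|x\|$ with

$$N(x)\in\{f\in S_{X^*}:f(x)>q\}\subset U_x.$$

Put $v(x)=z_{U_x}$ and $v(0)=0$.

Suppose x and $x'$ have the same pair $(n,q)$ and $N(x)(x')>q$. Then $N(x)\in U_x\cap U_{x'}$, so $U_x=U_{x'}$. Thus v is slicely constant on each of these countably many classes.

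**Step 2.** Let $\mathcal F$ be the smallest $\mathbb Q$-linear space of maps $X\to X$ that contains $x\mapsto v(x-\varphi(x))$ whenever it contains φ. It is countable. All its members are σ-slicely constant: apply Lemma 4 with $\psi_t(x)=v(x-t)$, and with $\psi_t$ independent of t for linear combinations.

Fix x, and let $Y_x$ be the norm closure of $\{\varphi(x):\varphi\in\mathcal F\}$. This is a closed linear subspace. We claim that $x\in Y_x$.

Otherwise $y\mapsto\|x-y\|$ is differentiable and bounded below on $Y_x$. Ekeland's variational principle gives $y\in Y_x$ with

$$\big\|N(x-y)|_{Y_x}\big\|<\tfrac12.$$

By continuity of N, we may take $y=\varphi(x)$ with $\varphi\in\mathcal F$. But then $v(x-y)$ belongs to the unit ball of $Y_x$, and $N(x-y)$ exceeds $\frac12$ at that vector. This contradiction proves the claim.

Given ε>0, the countably many sets $\{x:\|x-\varphi(x)\|<\varepsilon/3\}$, $\varphi\in\mathcal F$, therefore cover X. Split each into countably many pieces on which the corresponding φ is slicely constant. Every point of a piece lies in an open half-space whose intersection with that piece has diameter at most 2ε/3. By the quoted theorem, X has an equivalent LUR norm. ∎

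In particular, neither of the spaces in Theorems A and B has an equivalent Fréchet differentiable norm.
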